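\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\inter}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Lagrangian lifts of tropical varieties]{Lagrangian lifts of tropical varieties of any dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
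We prove that every smooth tropical variety in $\R^n$ lifts to a one parameter family of embedded Lagrangian submanifolds of $(\C^*)^n$ converging to a piecewise linear lift. For hypersurfaces, in every dimension, there is a family homeomorphic to Matessi's piecewise linear lift and converging to it. If no bound on the topology is required, then every tropical variety has an embedded lift, and every smooth one has a lift of Maslov class zero. We also show that the piecewise linear lift cannot in general be a manifold, and that the Bergman fan of the Fano matroid has no spin lift. The last fact disproves a conjecture of Hicks.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of main results}
Tropical varieties arose as limits of algebraic varieties. Mirror symmetry suggests that they are also limits of Lagrangian submanifolds. Matessi confirmed this for a smooth tropical hypersurface $\Xi$ in $\R^2$ or $\R^3$ (\cite[Theorem 1.1]{Ma1}, \cite{Ma2}). He defined a piecewise linear (PL) lift $\hat\Xi$ and found a family of smooth Lagrangians, homeomorphic to $\hat\Xi$, which converges to it. He expected a similar statement in every dimension and codimension. Lifts have since been found for hypersurfaces of any dimension \cite{Hi1} and for curves \cite{Mi,MR,SS}, and Hicks conjectured that every tropical variety has one \cite{Hi2}. We know of no general existence result when the dimension and the codimension both exceed one.

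Write $(\C^*)^n=\R^n\times T$, where $T$ is a real torus. Each cell $\tau$ of a tropical variety $\Xi$ has a conormal subtorus $T_\tau\subset T$, and we take as PL lift the Lagrangian polyhedron
\[ \Lambda=\bigcup_\tau \tau\times T_\tau . \]
An \emph{$\epsilon$-lift} of $\Xi$ is a properly embedded Lagrangian which lies over the $\epsilon$-neighborhood of $\Xi$ and consists of conormal tori away from the $\epsilon$-neighborhood of the cells of positive codimension (Definition \ref{lift}). A tropical variety is \emph{smooth} if it is locally the Bergman fan of a matroid, realizable or not.

\begin{thm}\label{main}
Let $\Xi\subset\R^n$ be a smooth tropical variety of any dimension. There are a constant $C$ and a smooth isotopy $\mathcal L_t$, $0<t\le1$, of Lagrangian submanifolds of $(\C^*)^n$ such that $\mathcal L_t$ is a $Ct$-lift of $\Xi$ and has Hausdorff distance at most $Ct$ from $\Lambda$.
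\end{thm}

In codimension one, Matessi's theorem holds verbatim for all $n$.

\begin{thm}\label{hyp}
Let $\Xi\subset\R^n$ be a smooth tropical hypersurface. There is a one parameter family of smooth Lagrangian submanifolds of $(\C^*)^n$ which are homeomorphic to Matessi's PL lift $\hat\Xi$ and converge to it in the Hausdorff topology.
\end{thm}

If we allow lifts with infinite topology, we can either drop smoothness or obtain a grading.

\begin{thm}\label{general}
Let $\Xi\subset\R^n$ be any tropical variety and let $\epsilon>0$.
\begin{itemize}
\item[a)] $\Xi$ has an $\epsilon$-lift.
\item[b)] If $n\geq3$ and $\Xi$ is smooth, it has a graded $\epsilon$-lift. This lift is oriented and has Maslov class zero.
\item[c)] If $n\geq 3$, then $\Xi$ has a graded $\epsilon$-lift after all weights are multiplied by a suitable positive integer.
\end{itemize}
\end{thm}

\subsection{What cannot be improved}
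Two natural strengthenings fail, already for smooth fans.

\begin{thm}\label{counter}
\begin{itemize}
\item[a)] Let $\Xi\subset\R^3$ be the tropical line with one vertex and four rays. Suppose that a closed subset of $\Xi\times T$ is, over each open ray $\sigma$, the product of that ray with a coset of $T_\sigma$. Then it is not a topological $3$-manifold.
\item[b)] The Bergman fan of the Fano matroid, a smooth tropical surface in $\R^6$, has no spin $\epsilon$-lift for any $\epsilon$.
\end{itemize}
\end{thm}

By a), the clause ``homeomorphic to the PL lift'' cannot be kept in higher codimension, whichever PL lift is chosen. The geometric lifts of \cite[Definition 3.0.2]{Hi2} are required to be spin, so b) disproves the conjecture, made in the introduction of \cite{Hi2}, that every tropical variety has one.

Some questions remain. The lifts in Theorem \ref{main} are not claimed to be orientable or connected. We do not know whether they can be graded, nor whether that theorem holds without smoothness. The lifts in Theorem \ref{general} are constructed separately for each $\epsilon$, although for a fan they can be dilated to form a family. We make no claim about Hamiltonian isotopy or Floer theory.

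\subsection{Sketch of the proofs}
We do not construct explicit local models for matroids. We show that a smooth $\Xi$ determines a canonical mod $2$ cycle on $\Lambda$, and we realize this cycle cell by cell using bordism, the $h$-principle and surgery. For graded lifts the bordism obstructions lie in the homology of $\Xi$, which vanishes below the top degree by a theorem of Adiprasito and Bj\"orner \cite{AB}. Ordinary surgery destroys gradings, so we also prove that in dimension at least three every double point of a graded Lagrangian can be removed locally (Theorem \ref{removal}). One consequence is that $\C^n$ contains a closed Lagrangian submanifold of Maslov class zero for every $n\ge3$.

\subsection{Earlier work}
The Lagrangians of Theorem \ref{hyp} are a symmetric version of Hicks's surgery of two sections \cite{Hi1}. What we add there is their homeomorphism type and their limit in $(\C^*)^n$. Sheridan and Smith lift arbitrary tropical $1$-cycles to graded immersions \cite[Theorem 4.11]{SS}. Haney gives a lift with a conical singularity for the line of Theorem \ref{counter} a) \cite{Ha}. For a fan, $\Lambda$ is the skeleton of \cite{FLTZ}.

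The passage from bordism to Lagrangian immersions goes back to Eliashberg and Audin \cite{Au}. Haskins and Pacini used it for filling problems, and noted the difficulty of making Maslov zero fillings embedded \cite{HP}. Our solution starts from the Maslov zero $S^1\times S^2\subset\C^3$ of Ekholm, Eliashberg, Murphy and Smith \cite{EEMS}, whose products give closed examples when $3$ divides $n$. The sign contradiction in Theorem \ref{counter} b) is a form of the classical obstruction to realizing the Fano plane outside characteristic two, compare \cite{DW}.

\subsection{Structure of the paper}
Section \ref{trop} contains the tropical geometry and Section \ref{bord} the facts we need on bordism. Theorems \ref{main}, \ref{hyp}, \ref{general} and \ref{counter} are proved in Sections \ref{lifting}, \ref{hypersurfaces}, \ref{generalizations} and \ref{examples} respectively. The Appendix deals with double points.

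\subsection{Notation}
The relative interior of a polyhedron $\tau$ is $\inter\tau$. We write $\sigma\gtrdot\tau$ if $\tau$ is a codimension one face of $\sigma$. The superscript $\lf$ denotes locally finite homology, that is, reduced homology of the one point compactification. The letter $C$ denotes constants independent of $t$.

\section{Tropical varieties and their piecewise linear lifts}\label{trop}

\subsection{The set-up}
Let $M\cong\Z^n$, $N=\Hom(M,\Z)$ and $T=N_\R/N$. The manifold $X=M_\R\times T\cong(\C^*)^n$ has the symplectic form $d\lambda$, where $\lambda=\inn{x}{dy}$. Let $\Log:X\to M_\R$ be the projection. We fix an inner product on $M_\R$, which identifies each tangent space of $X$ with $\C^n$. A \emph{grading} of a Lagrangian $L$ is a continuous function $\theta:L\to\R$ with $\det^2(TL)=e^{2\pi i\theta}$. It exists exactly when the Maslov class vanishes, and it orients $L$.

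\subsection{Tropical varieties}
Let $\Xi\subset M_\R$ be a finite polyhedral complex of pure dimension $d$ whose cells have rational slopes. We assume $0<d<n$, the other cases being trivial. Its $d$-cells are called facets and its $j$-skeleton is $\Xi_j$.

For a cell $\tau$ let $M_\tau\subset M$ be its tangent lattice and $T_\tau\subset T$ the subtorus annihilated by $M_\tau$. Let $p_\tau:M_\R\to (M/M_\tau)_\R$ be the affine projection sending $\tau$ to $0$, and put
\[ X_\tau=(M/M_\tau)_\R\times T_\tau=T^*T_\tau. \]
The cones generated by $p_\tau(\sigma)$, for $\sigma\supseteq\tau$, form the normal fan $F_\tau$. If $\sigma\gtrdot\tau$, the primitive generator $u_\sigma$ of the corresponding ray is a character of $T_\tau$ with kernel $T_\sigma$. We call $\Xi$ a \emph{tropical variety} if its facets have positive integer weights $w_\sigma$ such that $\sum_{\sigma\gtrdot\tau}w_\sigma u_\sigma=0$ whenever $\dim\tau=d-1$.

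The Bergman fan of a loopless matroid on a set $E$ lies in $\R^E/\R(1,\dots,1)$. Its cones are spanned by the indicator vectors $e_G$ along chains of proper nonempty flats $G$. We call $\Xi$ \emph{smooth} if its weights are $1$ and it is locally a Bergman fan in integral affine coordinates \cite{MZ}. A Bergman fan is the product of its lineality space with the fans of the connected components of the matroid. Moreover $\R$ and $\{0\}\subset\R^k$ are Bergman fans. Hence smoothness has the following consequence, which is all we use: \emph{each support $|F_\tau|$ is a product of Bergman fans in suitable coordinates on $M/M_\tau$.}

\begin{defi}\label{lift}
An \emph{$\epsilon$-lift} of $\Xi$ is a properly embedded Lagrangian submanifold $L\subset X$, without boundary, which outside the preimage of the $\epsilon$-neighborhood of $\Xi_{d-1}$ coincides with $\bigcup_\sigma\sigma\times S_\sigma$. Here $\sigma$ runs over the facets and $S_\sigma$ is a union of $w_\sigma$ distinct cosets of $T_\sigma$. The lift is \emph{graded} if it has a grading equal to $(n-d)/2$ on this part.
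\end{defi}

We often use the following form of Hoffman's error bound \cite{Ho}.

\begin{lem}\label{hoffman}
Fix a finite polyhedral complex. If $t$ is small and a point is within distance $t$ of each of several cells, then these cells intersect and the point is within $Ct$ of their intersection.
\end{lem}

\subsection{Half links}
Let $\xi$ be a covector which is nonzero on the rays of $F_\tau$. The cones of $F_\tau$ on which $\xi$ is negative away from the origin define a subcomplex $\Lk^-_\tau(\xi)$ of the link. It is the complex of bounded cells of $|F_\tau|\cap\{\xi=-1\}$, hence a deformation retract of that slice. So its homotopy type depends only on $|F_\tau|$ and $\xi$.

\begin{lem}\label{vanishing}
If $\Xi$ is smooth, then $H_p^{\lf}(\Xi)=0$ for $p<d$, with any coefficients.
\end{lem}

\begin{proof}
We use \cite[Theorem 2.1]{AB}. Take a loopless matroid of rank $r\ge2$ and a generic $\xi\in\R^E$ with $\xi(E)=0$. Then the poset of proper flats with $\xi(G)<0$ has dimension $r-2$ and is $(r-3)$-connected. In rank one the link is empty, and the half link of a product is the join of the half links. Therefore the reduced homology of $\Lk^-_\tau(\xi)$ is concentrated in degree $d-\dim\tau-1$.

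Fix a generic $a\in M_\R$ and let $x(\sigma)$ be the point of $\sigma$ nearest to $a$. Filter the locally finite cellular chains of $\Xi$ by $|x(\sigma)-a|$. The graded pieces split according to the point $x=x(\sigma)$. Suppose $x\in\inter\tau$. By convexity, the cells with $x(\sigma)=x$ are those $\sigma\supseteq\tau$ on whose cone in $F_\tau$ the covector $\xi=a-x$ is negative. They span the augmented chain complex of $\Lk^-_\tau(\xi)$, shifted by $\dim\tau+1$. Its homology lies in degree $d$. This proves the claim over $\Z$, and so for all coefficients.
\end{proof}

\subsection{The Lagrangian cycle}
We use polyhedral chains mod $2$, and regard a top dimensional chain as an $\F_2$-valued function defined away from finitely many walls. Let $m_\tau(\xi)\in\F_2$ count the cones of $F_\tau$, including $\{0\}$, on which $\xi$ is negative away from the origin. These are the multiplicities of the normal cycle of $\Xi$. Since $m_\tau(\xi)=1+\chi(\Lk^-_\tau(\xi))$, the function $m_\tau$ depends only on $|F_\tau|$. It vanishes if $|F_\tau|$ has nonzero lineality space, because the slice $\{\xi=-1\}$ is then contractible. When $\xi$ crosses the wall $u_\sigma^\perp$, only the cones containing $u_\sigma$ affect the count. Thus
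\begin{equation}\label{jump}
\partial m_\tau=\sum_{\sigma\gtrdot\tau}m_\sigma .
\end{equation}
The next result says that the normal cycle extends from a neighborhood of $0\in T$ to the whole torus.

\begin{prop}\label{cycle}
Let $\Xi$ be smooth. There are unique top dimensional chains $c_\tau$ in $T_\tau$ with $c_\tau=m_\tau$ near $0$ and $\partial c_\tau=\sum_{\sigma\gtrdot\tau}c_\sigma$. Hence
\[ Z=\sum_\tau\tau\times c_\tau\in H_n^{\lf}(\Lambda;\F_2) \]
is a cycle with multiplicity one over each facet.
\end{prop}

\begin{proof}
We use descending induction on $\dim\tau$. We prove at the same time that $c_\tau=0$ if $|F_\tau|$ has nonzero lineality space. For a facet, $c_\tau=1$.

The chain $b=\sum_{\sigma\gtrdot\tau}c_\sigma$ is a cycle, since every interval of length two in the face poset has two middle elements. By \eqref{jump}, its lift to the universal cover of $T_\tau$ bounds a unique function $\tilde c$ equal to $m_\tau$ near $0$. A deck translation $\gamma$ changes $\tilde c$ by a constant $\kappa(\gamma)$, and $\kappa$ is a homomorphism to $\F_2$. We must show that $\kappa=0$.

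Write $|F_\tau|$ as a product of Bergman fans of matroids on sets $E_i$. A ray $\sigma$ of $F_\tau$ which is not a ray of this product fan is interior to a cone of dimension at least two. Then $|F_\sigma|$ has lineality, so $c_\sigma=0$. The lift of $b$ is therefore supported on hyperplanes $y(G)\in\Z$, where $G$ is a proper nonempty subset of some $E_i$. Let
\[ \Delta=\prod_i\Big\{a\in\R_{>0}^{E_i}\ \Big|\ \sum_{e\in E_i} a_e=1\Big\}. \]
A choice $j=(j_i)$ of elements $j_i\in E_i$ gives a vertex $v_j$ of $\Delta$. The open convex set $\Delta-v_j$ lies in the universal cover, has $0$ in its closure and misses all these hyperplanes. So on it $\tilde c$ is constant and equal to $m_\tau$.

A covector in $\Delta-v_j$ is negative on $e_G$, for $G\subset E_i$, exactly when $j_i\in G$. Thus $m_\tau$ is the product over $i$ of the number of chains of proper flats containing $j_i$, the empty chain included. In rank one this number is $1$. In higher rank it is even, because these flats have a smallest member. So the value of $\tilde c$ on $\Delta-v_j$ does not depend on $j$. Hence $\kappa(v_j-v_{j'})=0$, and these vectors generate the deck group.

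Finally suppose that $|F_\tau|$ has nonzero lineality space. Then so does $|F_\sigma|$ for $\sigma\gtrdot\tau$, unless $u_\sigma$ spans that space. So $b$ is supported in a single connected subtorus of codimension one. The complement of this subtorus is connected, and $c_\tau=m_\tau=0$ near $0$. Thus $c_\tau=0$.
\end{proof}

\section{Lagrangian bordism}\label{bord}

A \emph{Lagrangian structure} on a manifold $W$ is a stable trivialization of $TW\otimes\C$. It is \emph{graded} if a real lift of its phase $\det^2:W\to S^1$ is chosen. A Lagrangian immersion in $X$ or $X_\tau$ induces such a structure, and so does a stable framing. Bordism of these structures gives homology theories $\Omega$ and $\Omega^{\gr}$, represented by the Thom spectra over $U/O$ and $SU/SO$ (see \cite{Au}). Locally finite classes are represented by proper maps. We need three facts.

\medskip
(B1) \emph{The spectrum $\Omega$ is a wedge of suspensions of $H\F_2$.} Indeed it is a commutative ring spectrum, since $U/O\to BO$ is an infinite loop map, and $\Omega_0=\F_2$. Every commutative ring spectrum of characteristic two splits in this way \cite{Wu}. Let $s:H\F_2\to\Omega$ be the summand in degree zero. The unit of $\Omega$ factors through $s$. So $s$ takes the fundamental class of a stably framed manifold to its Lagrangian bordism class.

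(B2) \emph{We have $\Omega_1^{\gr}=0$.} Two graded structures inducing the same orientation differ by a map to $SU$, which is simply connected. So every graded circle bounds a disc.

(B3) Let $K=K(\R,1)$, with $\R$ discrete, so that classes in $H^1(W;\R)$ are homotopy classes of maps $W\to K$. The reduced integral homology of $K$ is a rational vector space. By (B1), \emph{the projection induces an isomorphism $\Omega_*(Y\times K)\cong\Omega_*(Y)$ for every space $Y$.}

\medskip
We use the Gromov--Lees $h$-principle in the following form (\cite[\S3.4.2]{Gr}, \cite[Chapter 16]{EM}).

\begin{thm}\label{hprinciple}
Let $g$ be a map from a manifold $W$ to an open subset of $X$ or $X_\tau$ of dimension $2\dim W$. Suppose that $g$ is a Lagrangian immersion near a closed codimension zero submanifold $A$. Suppose also that the induced Lagrangian structure and the class of $g^*\lambda$ extend from $A$ to $W$. Then $g$ can be approximated in the fine $C^0$ topology by Lagrangian immersions which equal $g$ near $A$ and induce the extended structure up to homotopy relative to $A$.
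\end{thm}

To match the usual statement, note first that a stable trivialization of $TW\otimes\C$ destabilizes, because $U(m)\to U$ is $2m$-connected. Next, a closed extension of $g^*\lambda$ is exact on each handle of $(W,A)$. One can therefore apply the relative $C^0$-dense $h$-principle for Legendrian immersions to one handle at a time.

After a small perturbation, a proper Lagrangian immersion has only isolated transverse double points. Each can be removed by a Polterovich surgery in an arbitrarily small ball \cite{Po}. The trace of this surgery is a Lagrangian cobordism \cite[\S6]{BC}, so the class in $\Omega$ does not change.

\section{Lifting smooth tropical varieties}\label{lifting}

Here we prove Theorem \ref{main}. Let $z=s(Z)\in\Omega_n^{\lf}(\Lambda)$, with $Z$ as in Proposition \ref{cycle}.

\medskip
{\it Step 1: the local models.}
Choose radii $r_d<\dots<r_0$, with $r_0$ small and all ratios $r_{j-1}/r_j$ large. For a cell $\tau$ of dimension $j$ put
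\[
\begin{split}
O_j&=\{x\mid \dist(x,\Xi_i)>r_i\text{ for all } i\le j\},\qquad O_{-1}=M_\R,\\
U_\tau&=\{x\in O_{j-1}\mid \dist(x,\tau)<2r_j\}.
\end{split}
\]
By Lemma \ref{hoffman}, every cell within distance $10r_j$ of a point $x\in U_\tau$ contains $\tau$. So the distances from $x$ to these cells can be computed from $p_\tau(x)$ in the fan $F_\tau$, and the point $q_\tau(x)$ of $\tau$ nearest to $x$ lies in $\inter\tau$. It also follows that $U_\tau$ meets $U_\sigma$ only if one cell contains the other, and that
\[ O_{j-1}=O_j\cup\bigsqcup_{\dim\tau=j}U_\tau,\qquad O_j\cap U_\tau=\{x\in U_\tau\mid |p_\tau(x)|>r_j\}. \]

A \emph{model} at $\tau$ is a properly embedded Lagrangian $L^\tau$ in the part $\{|p|<2r_j\}\times T_\tau$ of $X_\tau$. Its \emph{cylinder} is the Lagrangian
\[ \{(x,y)\in U_\tau\times T_\tau\mid (p_\tau(x),y)\in L^\tau\}. \]
We will construct a Lagrangian $\mathcal L$ which is empty over $O_d$ and is the cylinder of a model over each $U_\tau$. For a facet $\sigma$ we take $L^\sigma=\{0\}\times T_\sigma$. The other models are found by descending induction. So suppose that the models in dimensions greater than $j$ fit together to give a Lagrangian $\mathcal L^{>j}$ over $O_j$.

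\medskip
{\it Step 2: the bordism class.}
Take a partition of unity subordinate to the cover of $M_\R$ by $O_d$ and the $U_\tau$, and let $\rho_\tau$ be the function supported in $U_\tau$. For $(x,y)\in\mathcal L^{>j}$ define
\[ G(x,y)=\Big(\sum_\tau\rho_\tau(x)q_\tau(x),\,y\Big). \]
If $\sigma$ is the largest cell with $\rho_\sigma(x)>0$, then $G(x,y)\in\inter\sigma\times T_\sigma$. Thus $G$ maps to $\Lambda$, and it moves points by at most $2r_0$. Put $\Lambda^{>j}=\Lambda-\Log^{-1}(\Xi_j)$. The map $G$ is proper over $\Lambda^{>j}$, so it defines a class $[\mathcal L^{>j}]\in\Omega_n^{\lf}(\Lambda^{>j})$. We add to the induction hypothesis that
\begin{equation}\label{hypothesis}
[\mathcal L^{>j}]=z|_{\Lambda^{>j}}.
\end{equation}
For $j=d-1$ this holds by (B1). Indeed $\sigma\times T_\sigma$ has constant tangent planes, so its Lagrangian structure comes from a framing.

\medskip
{\it Step 3: the filling.}
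Let $\dim\tau=j$. The models at the cells $\sigma\supsetneq\tau$ are invariant along $\tau$, and $T_\sigma\subset T_\tau$. So over $O_j\cap U_\tau$ the Lagrangian $\mathcal L^{>j}$ is the cylinder of a Lagrangian in $\{r_j<|p|<2r_j\}\times T_\tau$. The same formulas, with $r_j/2$ in place of $r_j$, extend the latter to $|p|>r_j/2$. Choose a regular value $r\in(r_j/2,r_j)$ of $|p|$ and discard the part with $|p|<r$. The boundary $Y_\tau$ of what remains is a closed manifold with a Lagrangian structure and a map to $T_\tau$.

Consider the exact sequence
\[
\bigoplus_{\dim\tau=j}\Omega_{n-j}(T_\tau)\to\Omega_n^{\lf}(\Lambda^{>j-1})\to\Omega_n^{\lf}(\Lambda^{>j})\xrightarrow{\partial}\bigoplus_{\dim\tau=j}\Omega_{n-j-1}(T_\tau).
\]
The extension of $\mathcal L^{>j}$ down to $|p_\tau|=r$ is a manifold with boundary, and $G$ is defined on it and proper over $\Lambda^{>j-1}$. Over a point of $\tau$ far from $\Xi_{j-1}$, the fibre of the boundary is $Y_\tau$. Hence $\partial[\mathcal L^{>j}]=([Y_\tau])_\tau$. By \eqref{hypothesis} this vanishes, so each $Y_\tau$ bounds some $W_\tau\to T_\tau$.

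Attaching the cylinders of the $W_\tau$ gives a class in $\Omega_n^{\lf}(\Lambda^{>j-1})$ with the same restriction as $z$. By exactness we can add closed components to the $W_\tau$ so that this class equals $z|_{\Lambda^{>j-1}}$. By (B3) we can then change $W_\tau$ by a bordism relative to its boundary so that the class of $\lambda|_{Y_\tau}$ extends over it.

Now Theorem \ref{hprinciple} gives a Lagrangian immersion of $W_\tau$ which continues the given Lagrangian and whose interior lies in $\{|p|<r\}\times T_\tau$. Remove its finitely many double points by surgery. The result is a model $L^\tau$, and \eqref{hypothesis} holds with $j-1$ in place of $j$.

We may also assume that $L^\tau$ projects onto $T_\tau$. Indeed, the graph of $\delta\, d|y|^2$ over a large ball in the universal cover of $T_\tau$ gives, for small $\delta$, an embedded Lagrangian disc in $\{|p|<r\}\times T_\tau$ which projects onto $T_\tau$. A compactly supported Hamiltonian isotopy carries a small disc of $L^\tau$ to this one. This completes the induction.

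\medskip
{\it Step 4: the family $\mathcal L_t$.}
Replace each $r_j$ by $tr_j$ and each model by its image under the conformally symplectic map $(p,y)\mapsto(tp,y)$. The conditions for the cylinders to fit together are statements about the normal fans, and are invariant under this dilation. So we obtain a Lagrangian $\mathcal L_t$, which is a $Ct$-lift.

Over the rescaled $U_\tau$, the vector field $t^{-1}p_\tau(x)\partial_x+\partial_t$ is tangent to $\bigcup_t\mathcal L_t\times\{t\}$ and has bounded length. Patching these fields with a partition of unity gives a field whose flow is an isotopy between the $\mathcal L_t$.

By construction $\mathcal L_t$ lies within $2tr_0$ of $\Lambda$. Conversely, let $(x,y)\in\tau\times T_\tau$, with $\dim\tau=j$. Moving $x$ inside $\tau$ by at most $Ct$, we can put it at distance more than $4tr_0$ from $\Xi_{j-1}$. As $L^\tau$ projects onto $T_\tau$, its cylinder then contains a point within $2tr_0$ of $(x,y)$. Theorem \ref{main} follows. \qed

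\section{Lifting tropical hypersurfaces}\label{hypersurfaces}

We now prove Theorem \ref{hyp}. Let $P\subset N_\R$ be a lattice polytope and let
\[ \phi(x)=\max_{v\in P\cap N}\ell_v(x),\qquad \ell_v(x)=\inn{v}{x}-\nu(v), \]
where $\nu$ induces a unimodular triangulation of $P$. The hypersurface $\Xi$ is the corner locus of $\phi$. (In \cite{Ma1} a minimum is used, which amounts to replacing $P$ by $-P$.) For a simplex $e$ of the triangulation, let $\check e$ be the set where $\phi=\ell_v$ for all vertices $v$ of $e$. Put
\[ \Gamma=\bigcup_e\check e\times e,\qquad \Gamma_1=\bigcup_{\dim e\ge1}\check e\times e . \]
Then $\Gamma$ is the graph of the subdifferential of $\phi$, and Matessi's PL lift is
\[ \hat\Xi=\{(x,[\pm y/2])\mid(x,y)\in\Gamma_1\}. \]
Let $y,y'\in e$. Barycentric coordinates and unimodularity show that $y-y'\in2N$ only if $y=y'$, and that $y+y'\in2N$ only if $y=y'$ is a vertex. So $\hat\Xi$ is the double of $\Gamma_1$ along $\bigcup_v\partial\check v\times\{v\}$.

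We identify $N_\R$ with $M_\R$ and recall a standard fact about a finite convex function. For $s>0$, the map $(x,y)\mapsto x+sy$ is a homeomorphism from the graph of its subdifferential onto $M_\R$. For $s=1$ the inverse is $1$-Lipschitz.

\medskip
{\it Step 1: the construction.}
Let $\phi_t$ be the convolution of $\phi$ with a radial mollifier supported in the ball of radius $t$, with $t$ small. The convex function $\phi_t-\ell_v\geq0$ vanishes at the points whose $t$-ball lies in $\check v$. If $x\notin\inter\check v$, then $\ell_{v'}(x)\ge\ell_v(x)$ for some $v'\ne v$. Averaging the inequality $\phi-\ell_v\ge\max(0,\ell_{v'}-\ell_v)$ gives $(\phi_t-\ell_v)(x)\ge3\kappa t$, for a constant $\kappa>0$. Put
\[ f_v=\frac{\phi_t-\ell_v}{\kappa t},\qquad A_v=\{f_v\le1\},\qquad \mathcal A=M_\R-\bigcup_v\inter A_v . \]
The sets $\{f_v\le2\}\subset\inter\check v$ are pairwise disjoint.

Choose a continuous nondecreasing function $g$, smooth on $(1,\infty)$, such that $g=0$ on $(-\infty,1]$, $g=1$ on $[2,\infty)$, and $g(u)=\sqrt{u-1}$ for $u$ slightly above $1$. Define
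\[ Y=v+g(f_v)(\nabla\phi_t-v)\ \text{ on }\check v,\qquad \mathcal L_t=\{(x,[\pm Y(x)/2])\mid x\in\mathcal A\}. \]
Then $Y=\nabla\psi$ for a $C^1$ convex function $\psi$, obtained from $\phi_t$ by replacing each $f_v$ with a convex nondecreasing function of $f_v$. So $\mathcal L_t$ is Lagrangian over $\inter\mathcal A$. Near $\partial A_v$ it is the image of the smooth hypersurface $\{f_v(x)=1+a^2\}\subset M_\R\times\R$ under
\[ (x,a)\mapsto\big(x,[v/2+a(\nabla\phi_t(x)-v)/2]\big). \]
This map is an embedding, since $\nabla\phi_t-v=\kappa t\nabla f_v\ne0$ there.

By Lemma \ref{hoffman}, the vertices $v$ for which $\check v$ meets the $t$-ball about $x$ span a simplex $e$, and $\dist(x,\check e)\le Ct$. We have $Y(x)\in e$, and $\dim e\ge1$ if $x\in\mathcal A$. The two sheets of $\mathcal L_t$ meet only where $Y(x)\in N$, that is, where $Y(x)$ is a vertex $v$. But $Y^{-1}(v)$ is the set of minima of $\psi-\ell_v$, which is $A_v$. So $\mathcal L_t$ is embedded and is the double of $\mathcal A$.

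\medskip
{\it Step 2: the limit.}
We have just seen that $\mathcal L_t$ lies within $Ct$ of $\hat\Xi$. Conversely let $(x_0,y_0)\in\Gamma_1$, and solve $x+Y(x)=x_0+y_0$. The point $(x,Y(x))$ is within $Ct$ of $\Gamma$, so by the Lipschitz property it is within $C't$ of $(x_0,y_0)$. If $y_0$ is farther than $C't$ from every vertex, then $x\in\mathcal A$. Every point of $\Gamma_1$ is within $O(t)$ of a point with this property. So the Hausdorff distance between $\mathcal L_t$ and $\hat\Xi$ is $O(t)$.

\medskip
{\it Step 3: the homeomorphism.}
The map $x+sy$ identifies $\Gamma_1$ with the complement of the interiors of the disjoint polyhedra $A'_v=\check v+sv$. Since $f_v$ is Lipschitz, $A_v$ is at positive distance from the complement of $\check v$. So $A_v\subset\inter A'_v$ for small $s$. Let $A''_v$ be disjoint closed metric neighborhoods of the $A'_v$.

The convex sets $A_v$, $A_v'$ and $A_v''$ have the same recession cone. Fix $o\in\inter A_v$. A ray from $o$ either stays in all three sets or leaves them at distances $\rho<\rho'<\rho''$. On a ray of the second kind, take the piecewise linear map which fixes $[0,\rho/2]$ and $[\rho'',\infty)$ and sends $\rho$ to $\rho'$. These maps extend by the identity to a homeomorphism supported in $A''_v$ which carries $A_v$ to $A'_v$. Hence $\mathcal A$ is homeomorphic to $\Gamma_1$, compatibly with the boundaries, and so are their doubles. \qed

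\section{Non-smooth varieties and graded lifts}\label{generalizations}

We prove Theorem \ref{general}. Let $h$ be the homology theory $h_*(Y)=\Omega_*(Y\times T\times K)$ in case a), and the same with $\Omega^{\gr}$ in cases b) and c).

Choose the cosets $S_\sigma$. Shrink each facet $\sigma$ slightly to a domain $\sigma'$ with smooth boundary. We do this so that the closure $R$ of $\Xi-\bigcup\sigma'$ lies in the $\epsilon/2$-neighborhood of $\Xi_{d-1}$ and deformation retracts properly onto $\Xi_{d-1}$. The Lagrangian $W_0=\bigcup\sigma'\times S_\sigma$ has the constant grading $(n-d)/2$ and a map to $K$ given by $\lambda$. So it defines a cellular chain
\[ a\in h_n^{\lf}(\Xi,R)=C_d^{\lf}\big(\Xi;h_{n-d}(\mathrm{pt})\big), \]
whose coefficient at $\sigma$ is the class of $S_\sigma\to T\times K$.

\begin{lem}\label{balance}
The chain $a$ is a cycle.
\end{lem}

\begin{proof}
It is enough to treat the graded case. Let $\dim\tau=d-1$. For a character $u$ of $T_\tau$, let $b(u)\in\Omega^{\gr}_{n-d}(T_\tau)$ be the class of a regular fibre of $u$ with its invariant framing. By Poincar\'e duality, $b(u)$ is the pullback under $u$ of the generator of the reduced $\Omega^{\gr}$-cohomology of $S^1$ in degree one. In the universal case $S^1\times S^1$, the defect $b(u+u')-b(u)-b(u')$ vanishes on $S^1\vee S^1$. So it comes from the reduced degree one cohomology of $S^2$, which is $\Omega_1^{\gr}=0$ by (B2). Hence $b$ is additive, and the balancing condition gives $\sum_{\sigma\gtrdot\tau}w_\sigma b(u_\sigma)=0$.

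The graded structure of $\sigma\times T_\sigma$ is translation invariant, so it is determined by its orientation. Since all facets have the same grading, the boundary orientation of $T_\sigma$ at $\tau$ is its orientation as a fibre of $u_\sigma$, up to a sign independent of $\sigma$. Fix a point $x_\tau\in\tau$. On each $S_\sigma$ with $\sigma\gtrdot\tau$, the class of $\lambda$ is the restriction of $x_\tau\in M_\R=H^1(T;\R)$. So the coefficient of $\tau$ in $\partial a$ is the image of $\pm\sum w_\sigma b(u_\sigma)$ under one map $T_\tau\to T\times K$, and it vanishes.
\end{proof}

Consider the Atiyah--Hirzebruch spectral sequence of the one point compactification of $\Xi$, which is a finite complex. The higher differentials of $a$ lie in subquotients of $H^{\lf}_{d-r}(\Xi;h_{n-d+r-1}(\mathrm{pt}))$, with $r\ge2$. In case a) they vanish by (B1). In case b) they vanish by Lemma \ref{vanishing}. In general they are torsion, so in case c) they vanish after the weights are multiplied by a suitable integer.

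Thus $a$ comes from $h_n^{\lf}(\Xi)$. This means that $\partial W_0$ bounds a manifold $W_1$ with a proper map to $R\times T$, over which the Lagrangian structure and the class of $\lambda$ extend. In cases b) and c) the grading extends too.

Apply Theorem \ref{hprinciple} to $W_0\cup W_1$, keeping $W_0$ fixed and moving points by less than $\epsilon/4$. After a generic perturbation we have a proper Lagrangian immersion of the form required in Definition \ref{lift}. Its double points are isolated and transverse, and they lie over the open $\epsilon$-neighborhood of $\Xi_{d-1}$. Remove them inside disjoint small balls, by Polterovich surgery in case a) and by Theorem \ref{removal} in cases b) and c). \qed

\section{Two examples}\label{examples}

We prove the two parts of Theorem \ref{counter}.

\subsection{The line with four rays}
The rays are generated by vectors $u_0,\dots,u_3$ with sum zero, any three of which form a basis of $M$. Suppose that the subset in the statement is a $3$-manifold. Let $S_0,\dots,S_3$ be the cosets over the rays and let $D\subset T$ be the fibre over the vertex. The set $D$ is closed and contains the $S_i$. By invariance of domain, $D-\bigcup S_i$ is open. So $D$ is the union of the $S_i$ and some chambers of their complement. At a generic point of each $S_i$, exactly one of the two sides belongs to $D$.

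Let $y$ be the point $S_1\cap S_2\cap S_3$. It lies on $k$ of the cosets, with $k=3$ or $4$, and these cut a small sphere about $y$ in $k$ great circles in general position. The link of our subset at $(0,y)$ has three parts:
\begin{itemize}
\item the union of the circles, with $k(k-1)$ vertices and $2k(k-1)$ edges;
\item the $f$ faces of one color in the chequerboard coloring;
\item one disc for each of the $k$ rays.
\end{itemize}
So its Euler characteristic is $f+k-k(k-1)$. If $k=3$ then $f=4$, which gives $1$. If $k=4$, the color classes consist of eight triangles and six quadrilaterals, which gives $0$ or $-2$. But the link in a topological $3$-manifold has the homology of $S^2$. \qed

\subsection{The Fano plane}
Let $E$ be the set of seven points of the Fano plane. The Bergman fan has a ray $e_p$ for each point, a ray $e_\ell$ for each line, and a facet for each flag $p\in\ell$. Every ray lies on three facets. We have $N=\{y\in\Z^E\mid \sum y_p=0\}$, and we write $\delta_{ab}\in N$ for the difference of the basis vectors at $a$ and $b$.

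Suppose that $L$ is a spin $\epsilon$-lift. Each four dimensional torus $T_\sigma$ inherits a spin structure. This differs from the invariant one by a homomorphism $\psi_\sigma:H_1(T_\sigma)\to\F_2$. A straight circle of primitive class $\beta$, with invariant normal framing, is non-bounding exactly when $\psi_\sigma(\beta)=0$.

\begin{lem}\label{parity}
Let $\tau$ be a ray and $S\subset T_\tau$ a two dimensional subtorus on which each $u_\sigma$, $\sigma\gtrdot\tau$, is either zero or primitive. In the second case let $\beta_\sigma$ be the class of the circle $S\cap T_\sigma$. Then $\sum(1+\psi_\sigma(\beta_\sigma))=0$, where the sum is over these $\sigma$.
\end{lem}

\begin{proof}
Take a large regular value $r$ of $|x|$ on $L$. The part $Q$ of $L$ with $|x|=r$ and $\dist(x,\tau)\le2\epsilon$ is a compact spin $5$-manifold. Its boundary consists of the three tori $S_\sigma$. Choose a homomorphism $\chi:T\to(S^1)^3$ with $T_\tau\cap\ker\chi=S$. A generic fibre of $\chi|_Q$ is a spin surface. It misses $S_\sigma$ if $u_\sigma|_S=0$. Otherwise it meets $S_\sigma$ in one straight circle of class $\beta_\sigma$. A compact spin surface has an even number of non-bounding boundary circles.
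\end{proof}

For a line $m=\{a,b,c\}$ put $s(a,b)=\psi_{cm}(\delta_{ab})$, which is symmetric in $a$ and $b$. We apply the lemma three times.

First take $\tau=e_m$ and $S$ spanned by $\delta_{ab}$ and $\delta_{bc}$. This gives
\begin{equation}\label{collinear}
s(a,b)+s(b,c)+s(c,a)=1\quad\text{for collinear }a,b,c .
\end{equation}

Next let $\ell$ be a line missing $a$ and $b$, so that $\ell\cap m=\{c\}$. Take $\tau=e_c$ and $S$ spanned by $\delta_{ab}$ and $\delta_{aa'}$, where $a'\in\ell-\{c\}$. Only the facets $cm$ and $c\ell$ contribute, and we get $s(a,b)=\psi_{c\ell}(\delta_{ab})$.

Finally take $\tau=e_\ell$ and $S$ spanned by $\delta_{ab}$ and $\delta_{cp}$, where $p\in\ell-\{c\}$. This gives $\psi_{c\ell}(\delta_{ab})=\psi_{p\ell}(\delta_{ab})$.

So $s(a,b)=\psi_{p\ell}(\delta_{ab})$ for all $p\in\ell$ and all distinct $a,b\notin\ell$. Every non-collinear triple in the Fano plane misses some line, and $\psi_{p\ell}$ is additive. Hence
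\begin{equation}\label{noncollinear}
s(a,b)+s(b,q)+s(q,a)=0\quad\text{for non-collinear }a,b,q .
\end{equation}
Choose a line $\{a,b,c\}$ and a point $q$ off it. Add \eqref{collinear} to the three relations \eqref{noncollinear} for the triples containing $q$ and two points of the line. Each term occurs twice, so $0=1$. \qed

\section{Appendix}

\begin{thm}\label{removal}
Let $m\ge3$ and let $P_0,P_1\subset\C^m$ be transverse graded Lagrangian planes. There is an embedded graded Lagrangian which agrees with $P_0\cup P_1$, and with its grading, outside a compact set.
\end{thm}

A transverse double point is linear in a suitable Darboux chart, and the solution can be scaled down. So any transverse double point of a graded Lagrangian immersion can be removed inside an arbitrarily small ball. The Whitney sphere is simply connected, hence graded, and we obtain the following.

\begin{cor}
For every $m\ge3$, the space $\C^m$ contains a closed embedded Lagrangian of Maslov class zero.
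\end{cor}

Recall from \cite{Se} that, up to linear symplectic maps and a common shift of the gradings, the pair $(P_0,P_1)$ is determined by its degree $k\in\Z$. Exchanging the planes replaces $k$ by $m-k$. Suppose that $P_0=\R^m$ has grading $0$, and that $P_1$ is the graph of $dQ$ for a nondegenerate quadratic form $Q$, with a grading which tends to $-\mu$ as $Q$ is scaled to zero. Then $k=\mu+\ind Q$. Gradings depend only on the homotopy class of the trivialization of $\det^2$, so we can transport them by Darboux charts, Weinstein charts and cotangent lifts.

Call $(m,k)$ \emph{removable} if the conclusion of the theorem holds in degree $k$. Polterovich surgery preserves gradings in degree one \cite[\S2]{Se}. So $(m,1)$ and $(m,m-1)$ are removable for $m\geq2$.

\begin{lem}\label{three}
Every $(3,k)$ is removable.
\end{lem}

\begin{proof}
By \cite[Corollary 1.6]{EEMS} there is a Lagrangian embedding of $Y=S^1\times S^2$ in $\C^3$ with Maslov class zero. Translate $Y$ off $\R^3$, join the two by an arc, and push $Y$ along the arc across $\R^3$. Near the arc, $Y$ becomes the graph of the differential of a function with a cancelling pair of critical points. So there are exactly two intersection points, of consecutive degrees. Shift the grading of $Y$ to make these degrees $1$ and $2$, and perform both surgeries. We get an embedded graded Lagrangian
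\[ B\cong\R^3\#(S^1\times S^2)\#(S^1\times S^2) \]
which equals $\R^3$ outside a compact set.

We next construct a closed $1$-form on $B$. On $S^1\times S^2$, modify the form $d\vartheta$ pulled back from $S^1$ by creating a pair of zeros of indices $0$ and $1$. Remove a small sublevel ball about the zero of index $0$. The remaining piece has one zero, of index $1$, and the local primitive increases as we enter it through its boundary. So it can be glued in place of a small superlevel ball about any nondegenerate local maximum. Start with $Q=-|q|^2$ on $\R^3$, create a pair of critical points of indices $2$ and $3$, and replace both maxima in this way. We obtain a closed form $\alpha$ on $B$, equal to $dQ$ outside a compact set, whose zeros have indices $1$, $1$ and $2$.

Take a Weinstein neighborhood of $B$ which is the standard $T^*\R^3$ outside a compact part of $B$. Let $B'$ be the graph of $\delta\alpha$ for small $\delta>0$, with its grading shifted by $-\mu$. At infinity $B\cup B'$ is a pair of planes of degree $k=\mu+3$. Its double points have degrees $k-2$, $k-2$ and $k-1$. So $(3,k)$ is removable if $(3,k-1)$ and $(3,k-2)$ are. Starting from $k=1,2$ we reach all $k\geq1$, and the symmetry $k\mapsto3-k$ gives the rest.
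\end{proof}

\begin{lem}\label{families}
Let $\phi:\R^j\to\R$ equal a nondegenerate quadratic form $Q$ outside a compact set. Suppose that its critical set is a finite disjoint union of closed manifolds $\Sigma$. Suppose that each $\Sigma$ has a product neighborhood on which $\phi$ is a constant plus a nondegenerate quadratic form, of index $i_\Sigma$, in the normal variables. If $m\ge j$ and every $(m-\dim\Sigma,\mu+i_\Sigma)$ is removable, then so is $(m,\mu+\ind Q)$.
\end{lem}

\begin{proof}
On $\R^j\times\R^{m-j}$ consider
\[ \Phi(u,z)=Q(u)+|z|^2+\beta(z)(\phi-Q)(u). \]
Here $\beta$ has compact support, equals $1$ near $0$, and varies so slowly that $\partial_z\Phi\ne0$ for $z\ne0$. Then $\Phi$ has the same critical manifolds and indices as $\phi$. Consider the zero section and the graph of $d\Phi$, with grading shifted by $-\mu$. Near $\Sigma$, inside $T^*\Sigma\times\C^{m-\dim\Sigma}$, their union is the product of $\Sigma$ with a pair of planes of degree $\mu+i_\Sigma$. Replace this pair by a small embedded solution.
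\end{proof}

\begin{proof}[Proof of Theorem \ref{removal}]
The function $|u|^2$ on $\R^j$ can be changed in a ball to a radial function with a local maximum at $0$, a sphere $S^{j-1}$ of minima, and no other critical points. Apply Lemma \ref{families} to this function and to its negative. We find that if every degree is removable in dimension $m-j+1$, then $(m,k)$ is removable exactly when $(m,k+j)$ is.

For $m\ge5$ we can take $j=2$ and $j=3$, and reach $k=1$ from any degree. So by induction it remains to treat $m=4$. Here Lemma \ref{three} allows $j=2$. As $(4,1)$ is removable, it is enough to remove $(4,0)$.

In $\R^3$ let $S$ be the ellipsoid $x^2+y^2+4z^2=4$ and let $c$ be the unit circle in the $yz$-plane. The circle lies inside $S$ and touches it at the two poles. Let $O$ be a regular neighborhood of $S\cup c$. It consists of a solid torus about $c$ and a thickened annulus $S^1\times[-1,1]\times[-1,1]$, attached along $S^1\times\{\pm1\}\times[-1,1]$. The complement of $O$ has two components. The outer one is a product of $S^2$ with a ray. The closure $H$ of the inner one is the product of an interval with a disc with two holes. So $H$ is a solid torus with one $1$-handle attached, and $\Sigma=\partial H$ has genus two.

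These decompositions give functions on $O$ and $H$ which attain their maximum, equal to $1$, exactly on the boundary. Together they have two circles of minima, one critical circle of index $1$ and one critical point of index $1$, all in the product form of Lemma \ref{families}. Glue the two functions across $\Sigma$ in the form $1-s^2$, where $s$ is a normal coordinate. Extend over the outer component without critical points, so that the result is $Q=x^2+y^2+z^2$ outside a compact set.

Now apply Lemma \ref{families} with $m=4$ and $\mu=0$. The circles have normal dimension three, so Lemma \ref{three} applies to them. The isolated point has type $(4,1)$ and the surface $\Sigma$ has type $(2,1)$, and both are removable. Hence $(4,0)$ is removable.
\end{proof}

\end{document}
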